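\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\usepackage[title]{appendix}
\usepackage{hyperref}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{Free boundary regularity for a tumor growth model\\ with nutrient and necrosis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the incompressible limit, the porous medium model of tumor growth with a nutrient becomes a weak form of a Hele-Shaw problem. When cells die for lack of nutrient, the free boundary both advances and recedes. The existing regularity theory relies on monotonicity in time and does not apply.

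We develop a partial regularity theory for this case, in every dimension $d\ge2$ and for all times. The set where the pressure is positive is open. Except for one resonant value of the parameters, it coincides almost everywhere with its closure and with the saturated zone, which answers a question of David and Perthame. Away from the survival threshold of the nutrient, this set has locally finite perimeter in space-time, and Darcy's law holds pointwise at almost every point of its reduced boundary. The front is a $C^{2,\alpha}$ hypersurface near almost every point where it recedes. It is Reifenberg flat near almost every point where it advances, and $C^{1,\alpha}$ if it invades healthy tissue. The main tools are a curvature estimate for the level sets of the pressure, extracted from the $L^1$ contraction, and an iteration which discards a small set of times at each scale.
\end{abstract}

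\noindent\makebox[1in]{\hrulefill}\newline
2020 \textit{Mathematics Subject Classification.} 35R35; 35B45; 35B65; 35K65; 35Q92; 76D27.
\newline\textit{Keywords and phrases.} Tumor growth; Necrotic core; Hele-Shaw problem; Free boundary regularity; Obstacle problem.

\section*{Introduction}

We study the incompressible model of tumor growth
\begin{equation}\label{lim}
\begin{cases}
\partial_t n-\Delta p=nG(p,c),\qquad\qquad x\in\R^d,\ t>0,\\[3pt]
\partial_t c-\Delta c+nH(c)=(c_B-c)K(p),\\[3pt]
0\le n\le1,\qquad p\ge0,\qquad p(1-n)=0.
\end{cases}
\end{equation}
The unknowns are the cell density $n$, the pressure $p$ and the nutrient concentration $c$, which tends to $c_B$ at infinity. The system is the limit, as $\gamma\to\infty$, of the compressible model in which the density solves
\begin{equation}\label{pme}
\partial_t n_\gamma-\diver(n_\gamma\nabla p_\gamma)=n_\gamma G(p_\gamma,c_\gamma),\qquad p_\gamma=n_\gamma^\gamma .
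\end{equation}
The growth rate $G$ is negative when $c$ is below a survival threshold. This produces the \textit{necrotic core} of the tumor.

Formally, \eqref{lim} describes the motion of the set $\Oc(t)=\{p(t)>0\}$ by the rules
\begin{equation}\label{geo}
\begin{cases}
-\Delta p=G(p,c),\quad n=1&\text{in }\Oc(t),\\
\partial_t n=nG(0,c),\quad n<1&\text{outside }\Oc(t),\\
(1-n^e)V=|\nabla p|&\text{on }\partial\Oc(t),
\end{cases}
\end{equation}
where $V$ is the outward normal velocity and $n^e$ is the density just outside. We ask to what extent the weak solution has a free boundary that is a hypersurface and moves according to \eqref{geo}.

\paragraph*{Motivation and previous works.}
Perthame, Quir\'os and V\'azquez \cite{PQV} derived \eqref{lim} from \eqref{pme} and proved uniqueness. David and Perthame \cite{DP} established the complementarity relation $p(\Delta p+G)=0$, which is a weak form of the first line of \eqref{geo}. They left open whether $\{p>0\}$ and $\{n=1\}$ coincide.

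Much more is known when cells do not die. Without nutrient, Mellet, Perthame and Quir\'os \cite{MPQ} identified the two sets and, for $d\le3$, proved partial regularity of the free boundary. Kim and Po\v{z}\'ar \cite{KP} obtained the velocity law in the viscosity sense. With a nutrient and a positive growth rate, regularity was studied by Jacobs, Kim and Tong \cite{JKT} and by Collins, Jacobs and Kim \cite{CJK}, and the singularities were recently described by Collins, Kim and Munoz \cite{CKM}. For the classical injection problem we refer to \cite{BKM,FRS}. In all these works $\Oc(t)$ increases with $t$. It is then the positivity set of the Baiocchi transform $\int_0^tp$, which solves an obstacle problem.

For a growth rate that changes sign, the closest work is that of Guillen, Kim and Mellet \cite{GKM}. They showed that $p(t)$ solves an obstacle problem inside the saturated set, and they obtained the velocity law in a measure form and in the sense of comparison with barriers. They point out that it was not known whether the boundary of the saturated set has measure zero. Travelling waves and one-dimensional solutions with a necrotic core were constructed in \cite{PTV,DSZ}. The regularity of the free boundary for a sign-changing source is described as largely open in \cite{CKM}.

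\paragraph*{Difficulties and strategies.}
With necrosis, the Baiocchi transform only sees the union of the past positions of $\Oc(t)$. The $BV$ bound on $n$ does not see a receding front either, because $n$ is continuous across it. Moreover, the front has a memory: when it advances again, it must first refill the tissue which it has left behind. We use three ideas.

$\bullet$ The pressure can jump upwards in time, but its rate of decrease is bounded by a function which is almost subharmonic and vanishes outside the saturated zone. This replaces the Aronson-B\'enilan inequality used in \cite{PQV,MPQ}. For positive sources, lower bounds on $\partial_tp$ appear in \cite{CJK,CKM}.

$\bullet$ The nonnegative term which is usually dropped in the proof of the $BV$ estimate controls the curvature of the level sets of $p$. The resulting quantity is a weighted version of that of Sternberg and Zumbrun \cite{SZ}. Testing it against a truncation of $p/|\nabla p|^2$ bounds the perimeter of advancing and receding fronts at once. This plays the role of the estimate of Brezis and Kinderlehrer \cite{BK} for the obstacle problem.

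$\bullet$ A receding front solves an obstacle problem only if none of its parts is advancing, and an upward jump of the pressure can make a small part advance. We show that, near a flat receding front, such events affect a summable fraction of times at each scale.

\paragraph*{Plan of the paper.}
Section~\ref{sec:main} contains the assumptions and the results. In Section~\ref{sec:prelim} we bound $\partial_tp$ from below and identify the saturated zone. Section~\ref{sec:strong} is devoted to curvature and perimeter, and Section~\ref{sec:law} to the velocity law. The advancing and receding fronts are treated in Sections~\ref{sec:adv} and~\ref{sec:rec}. The elliptic tools are gathered in Appendix~\ref{app}.

\section{Notations, assumptions and main results}\label{sec:main}

\paragraph*{Notations.}
We let $d\ge2$, $Q=\R^d\times(0,\infty)$ and $Q_T=\R^d\times(0,T)$. Positive and negative parts are written $|w|_\pm$, and $\partial^*$ is the reduced boundary. The letter $G$ without arguments stands for the function $G(p,c)$ of $(x,t)$. We set
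\[
g=G(0,c),\qquad Q^\pm=\{\pm g>0\},\qquad Q^*=Q^+\cup Q^-,\qquad \Lambda=\max_{[0,p_H]\times[0,c_B]}|G| .
\]
The sets $Q^\pm$ are open, since $c$ is continuous in $Q$.

\paragraph*{Assumptions.}
As in \cite{DP}, the functions $G,H,K$ are smooth and, for positive constants $\beta,p_H,p_B$,
\begin{gather*}
\partial_pG<-\beta,\qquad\partial_cG\ge0,\qquad G(p_H,c_B)\le0,\qquad H'\ge0,\qquad H(0)=0,\\
K'\le0,\qquad 0\le K\le1,\qquad K(p)=0\ \text{ for }p\ge p_B .
\end{gather*}
Only the last assertion of Theorem~\ref{T1} uses the non-resonance condition
\begin{equation}\label{N}
G(0,\cdot)\text{ has a single zero }c_*\text{ in }[0,c_B],\qquad H(c_*)\neq(c_B-c_*)K(0).
\end{equation}
The inequality says that the constants $(n,p,c)=(1,0,c_*)$ do not solve the equations in \eqref{lim}.

\paragraph*{Initial data.}
The data $n_\gamma^0$ are supported in a fixed ball, $0\le p^0_\gamma\le p_H$ and $0\le c_\gamma^0\le c_B$. The functions $n_\gamma^0$ and $c_B-c^0_\gamma$ converge in $L^1$ to $n^0$ and $c_B-c^0$, and
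\[
\|\nabla p_\gamma^0\|_{L^2}+\|\Delta p_\gamma^0\|_{L^2}+\|\nabla c_\gamma^0\|_{L^2}
+\|(\partial_tn_\gamma)^0\|_{L^1}+\|(\partial_tc_\gamma)^0\|_{L^1}+\|\nabla n_\gamma^0\|_{L^1}\le C .
\]
We also assume that $n^0$ is continuous at almost every point. Any compactly supported $n^0\in BV$ with this property and with values in $[0,1]$ is allowed: mollify it at scale $1/\gamma$ and multiply it by $1-\gamma^{-1/2}$. In the sequel $(n,p,c)$ is the limit solution.

\paragraph*{Main results.}

\begin{thm}[The saturated zone]\label{T1}
The pressure has a lower semicontinuous representative, so that $\Oc=\{p>0\}$ is open in $Q$. For every $t>0$, $p(t)$ belongs to $H^1_0(\Oc(t))$ and is a classical solution of $-\Delta p=G(p,c)$ in $\Oc(t)$. For a.e.\ $x$ and all $t$,
\begin{equation}\label{formula}
n(x,t)=\exp\int_{\theta(x,t)}^tg(x,s)\,ds,\qquad\theta(x,t)=\sup\{s\le t;\ x\in\Oc(s)\},
\end{equation}
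with $n(x,t)=n^0(x)\exp\int_0^tg$ instead if there is no such $s$. Up to null sets of $Q$,
\[
\Oc\subset\overline{\Oc}\subset\{n=1\}\subset\Oc\cup\{g=0\}.
\]
If \eqref{N} holds, then $\Oc$, $\overline\Oc$ and $\{n=1\}$ coincide almost everywhere.
\end{thm}

\begin{thm}[Curvature and perimeter]\label{T2}
For all $T>0$,
\begin{equation}\label{curv}
\iint_{\Oc\cap Q_T\cap\{\nabla p\ne0\}}|\nabla p|\,\Big|\nabla\frac{\nabla p}{|\nabla p|}\Big|^2\le C(T),
\qquad\nabla p\in L^1\big(0,T;BV(\R^d)\big).
\end{equation}
Moreover, $\Oc$ has locally finite perimeter in $Q^*$, as a subset of $\R^{d+1}$.
\end{thm}

Let $\Gamma^*$ be the set of points of $\partial^*\Oc\cap Q^*$ where the outer normal is not parallel to the time axis. We write this normal as $(\nu,-V)/\sqrt{1+V^2}$ with $|\nu|=1$, and we call $n^e$ the outer trace of the $BV$ function $n$. For a.e.\ $t$, the section $\Gamma^*(t)$ agrees with $\partial^*\Oc(t)\cap\{g(t)\neq0\}$ up to an $\Hc^{d-1}$-null set, and the section of $(\partial^*\Oc\cap Q^*)\setminus\Gamma^*$ is $\Hc^{d-1}$-null. On $\Gamma^*$, the measures $\Hc^d$ and $d\Hc^{d-1}dt$ have the same null sets. See \cite[Chapter 18]{Mag} for these facts.

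\begin{thm}[Velocity law and regularity]\label{T3}
For a.e.\ $t$,
\begin{equation}\label{flux}
\Delta p+G(p,c)\one_{\Oc(t)}=(1-n^e)V\,\Hc^{d-1}\llcorner\partial^*\Oc(t)\qquad\text{in }\{g(t)\ne0\}.
\end{equation}
At $\Hc^d$-almost every $(x_0,t_0)\in\Gamma^*$, with $n^e$, $V$ and $\nu$ evaluated at this point,
\begin{equation}\label{law}
p(x,t)=(1-n^e)V\,\big|V(t-t_0)-(x-x_0)\cdot\nu\big|_++o\big(|x-x_0|+|t-t_0|\big),
\end{equation}
and the following holds.
\begin{enumerate}
\item[(a)] \emph{Receding front.} If $V<0$, then $g(x_0,t_0)<0$ and $n^e=1$. In a neighborhood of $x_0$, the topological boundary $\partial\Oc(t_0)$ is a hypersurface of class $C^{2,\alpha}$ for all $\alpha<1$, on which $p=|\nabla p|=0$.
\item[(b)] \emph{Advancing front.} If $V>0$, then $n^e<1$. For every $\eps>0$ there is a space-time neighborhood of $(x_0,t_0)$ in which all the topological boundaries $\partial\Oc(t)$ are $\eps$-Reifenberg flat. If $n^e=0$ and $x_0\notin\supp n^0$, they are hypersurfaces of class $C^{1,\alpha}$ for some $\alpha>0$.
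\end{enumerate}
\end{thm}

Here $\eps$-Reifenberg flat means that, in each small ball of radius $\rho$ centered on $\partial\Oc(t)$, the set $\Oc(t)$ coincides with a half-ball outside a slab of width $\eps\rho$. For small $\eps$, such a boundary is a topological hypersurface.

Theorem~\ref{T3} says nothing on the threshold set $\{g=0\}$, where the right-hand side of the pressure equation degenerates. At points where $V=0$ it gives only the expansion \eqref{law}. We do not estimate the dimension of the exceptional set.

\section{Preliminary estimates}\label{sec:prelim}

We fix $T$ and work in $Q_T$. The following facts are proved in \cite{PQV} and in \cite[Proposition 2.1, Theorem 3.2 and Appendix A]{DP}.

\begin{prop}[Known estimates]\label{known}
The supports of $n_\gamma(t)$ stay in a fixed compact subset of a ball $\Omega_T$, and $0\le p_\gamma\le p_H$, $0\le c_\gamma\le c_B$. Uniformly in $\gamma$, the functions $\partial_tn_\gamma$ and $\nabla n_\gamma$ are bounded in $L^\infty(0,T;L^1)$, and
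\[
\|\partial_tp_\gamma\|_{L^1(Q_T)}+\|\nabla p_\gamma\|_{L^4(Q_T)}+\|\sqrt{p_\gamma}\,D^2p_\gamma\|_{L^2(Q_T)}+\|\nabla_{x,t}c_\gamma\|_{L^2(Q_T)}\le C .
\]
The solutions converge in $L^1_{loc}$ to a solution $(n,p,c)$ of \eqref{lim}.
\end{prop}

In particular $n$ is Lipschitz in time with values in $L^1$, $nG\in L^1(0,T;BV)$ and $p^2\in L^2(0,T;H^2)$. Since $(\partial_t-\Delta)c_\gamma$ is bounded, $\partial_tc_\gamma$ and $D^2c_\gamma$ are bounded in $L^q_{loc}(Q)$ for all $q<\infty$. Hence $c(t)\in C^{1,\alpha}$ for all $\alpha<1$, locally uniformly in $Q$.

\begin{lemma}[Decrease of the pressure]\label{psi}
There are $k\in L^{2d}_{loc}(Q_T)$ and $\psi\in L^2_{loc}(0,T;H^1)$, with $k\ge1+\|\partial_cG\|_\infty|\partial_tc|$ in $\Omega_T$ and $\psi\ge0$, such that
\[
\partial_tp\ge-\psi,\qquad\Delta\psi\ge-k,\qquad\psi=0\ \text{ a.e.\ in }\{n<1\}.
\]
Consequently $\partial_tp\ge-a(t)$, where $a(t)=C\|k(t)\|_{L^{2d}(\Omega_T)}$ belongs to $L^{2d}_{loc}(0,T)$.
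\end{lemma}

\begin{proof}
Set $u_\gamma=\frac\gamma{\gamma+1}n_\gamma^{\gamma+1}$, so that $\partial_tn_\gamma=\Delta u_\gamma+n_\gamma G(p_\gamma,c_\gamma)$ and $u_\gamma\to p$. We may assume that $n_\gamma$ is smooth and positive. Indeed, for fixed $\gamma$ we can pose this equation on a large torus, cut off and mollify the coefficient $c_\gamma$, and replace $u^0_\gamma$ by a positive mollification. The $L^1(Q_T)$ bounds on $\partial_tn_\gamma$ and $\partial_tu_\gamma=n_\gamma\partial_tp_\gamma$ persist, with the proof of \cite{DP}, and a diagonal sequence has the same limit.

Let $z=|\partial_tu_\gamma|_-$, $b=1/(\gamma p_\gamma)$ and $k_\gamma=1+2\|\partial_cG\|_\infty|\partial_tc_\gamma|$. We have $\partial_tn_\gamma=b\,\partial_tu_\gamma$, and $n_\gamma\le2$ for large $\gamma$. Differentiating the equation in time gives, on $\{z>0\}$,
\[
\partial_t(bz)-\Delta z+\beta z\le Cbz+k_\gamma,\qquad\partial_tb=\frac{\gamma b^2z}{n_\gamma}\ge\frac\gamma2b^2z .
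\]
Therefore, for every convex $\Phi\in C^{1,1}$ with $\Phi(0)=\Phi'(0)=0$,
\begin{equation}\label{Phi}
\partial_t\big(b\Phi(z)\big)+\frac\gamma2b^2z\,(z\Phi'-\Phi)+\Phi''|\nabla z|^2+\beta z\Phi'\le\Delta\Phi(z)+(Cbz+k_\gamma)\Phi' .
\end{equation}
We take $\Phi=z^2/2$, multiply by $t^2$ and integrate. Since $Ct\,bz^2\le\frac\gamma8t^2b^2z^3+Cz/\gamma$, we obtain
\[
\iint t^2\big(\gamma b^2z^3+|\nabla z|^2+z^2\big)\le C,\qquad\text{and thus}\qquad\iint t\,bz^2\le C\gamma^{-1/2}.
\]
Let $\psi$ and $k$ be weak limits of $z$ and $k_\gamma$. Then $\partial_tp\ge-\psi$.

Next we take $\Phi'=\min(z/\eps,1)$ in \eqref{Phi}. The terms $b\Phi$ and $bz\Phi'$ are at most $bz^2/\eps$, so they tend to zero in $L^1_{loc}$, and $|\Phi(z)-z|\le\eps$. Letting $\gamma\to\infty$ and then $\eps\to0$ gives $\Delta\psi\ge-k$. On $\{n<1\}$, the function $z=\gamma n_\gamma^\gamma|\partial_tn_\gamma|_-$ tends to zero in measure, so $\psi=0$ there. In particular $\psi(t)\in H_0^1(\Omega_T)$, and the maximum principle gives $\psi\le a(t)$.
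\end{proof}

\paragraph*{Pointwise definition of the pressure.}
For $0\le s<t$, the function $W_{s,t}=\int_s^tp$ satisfies
\begin{equation}\label{W}
\Delta W_{s,t}=n(t)-n(s)-\int_s^tnG .
\end{equation}
It is thus bounded in $W^{2,q}$ for all $q<\infty$, and continuous in $(x,s,t)$. Let $A$ be a primitive of $a$. By Lemma~\ref{psi}, $t\mapsto W_{0,t}(x)+\int^tA$ is convex for every $x$. We define, at every point,
\[
p(x,t)=\lim_{\delta\downarrow0}\bar p_\delta(x,t),\qquad\bar p_\delta(x,t)=\delta^{-1}W_{t-\delta,t}(x).
\]
Then $p+A$ is nondecreasing and left-continuous in $t$. It is the increasing limit of the continuous functions $\bar p_\delta+\fint_{t-\delta}^tA$, so $p$ is lower semicontinuous. By the same convexity argument, any local upper bound for $\psi$ limits the decrease of $p(x,\cdot)$ at every point $x$.

\paragraph*{Equation for the pressure.}
Fix $t>0$. Since $\Oc$ is open and $n\in C([0,T];L^1)$, we have $n(t)=1$ a.e.\ in $\Oc(t)$. On compact subsets of $\Oc(t)$ and for small $\delta$, \eqref{W} reads $-\Delta\bar p_\delta=\fint_{t-\delta}^tG$. Hence $-\Delta p(t)=G$ in $\Oc(t)$, and $p(t)\in C^3(\Oc(t))$ by Schauder estimates. The functions
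\begin{equation}\label{pdelta}
p_\delta=\big|\bar p_\delta-2(A(t)-A(t-\delta))\big|_+
\end{equation}
have compact support in $\Oc(t)$ and converge to $p(t)$ at every point. They are bounded in $H^1$, because $\Delta\bar p_\delta$ is bounded in $L^1$. Thus $p(t)\in H^1_0(\Oc(t))$.

Testing the equation with $\zeta\min(p/\eps,1)$, $\zeta\ge0$, shows that $\mu_t:=\Delta p(t)+G\one_{\Oc(t)}$ is a nonnegative measure. With $\mu=\mu_t\,dt$ we recover the form of the equation found in \cite{GKM},
\begin{equation}\label{mu}
\partial_tn=\mu+ng\one_{\{p=0\}}\ge-\Lambda .
\end{equation}
The measure $\mu_t$ is singular. Indeed, let $x$ be a density point of $\{p(t)=0\}$ with $\mu_t(B_r(x))=O(r^d)$. Lemma~\ref{ell}(ii) and $\Delta p\ge-\Lambda$ give $\sup_{B_r(x)}p=O(r^2)$. Then $\fint_{B_r(x)}p=o(r^2)$, and testing with a cut-off function gives $\mu_t(B_r(x))=o(r^d)$.

\paragraph*{Formula for the density.}
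By \eqref{mu}, $n(x,t)+\Lambda t$ is nondecreasing for a.e.\ $x$, and we take its left-continuous version. It satisfies $n=1$ when $p>0$. For a.e.\ $x$ and all rational $s<t$ such that $W_{s,t}(x)=0$, we have $\Delta W_{s,t}(x)=0$. By \eqref{W}, $\partial_tn=ng$ on each open time interval where $p(x,\cdot)=0$. Since $n$ has no downward jump, \eqref{formula} follows.

\paragraph*{Upper bound for $\partial_tc$.}
Let $v=(c(\cdot+\delta)-c)/\delta$. Since $H\ge0$, $K'\le0$, $\partial_tn\ge-\Lambda$ and $\partial_tp\ge-a$, we have
\[
(\partial_t-\Delta)v\le C\Big(1+|v|+\fint_t^{t+\delta}a\Big).
\]
Both $v$ and the right-hand side are bounded in $L^{2d}_{loc}$, and $2d>(d+2)/2$. The local maximum principle shows that
\begin{equation}\label{ct}
\partial_tc\ \text{ is locally bounded from above in }Q .
\end{equation}

The next lemma rules out small islands of positive pressure accumulating in the unsaturated zone. Limits as $y\to x$ are taken outside a null set.

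\begin{lemma}\label{dust}
For a.e.\ $x$ the following holds. If $n(x,t_0)<1$, there is $s<t_0$ such that $\{x\}\times[s,t_0)$ does not meet $\overline\Oc$ and $n(\cdot,s)$ is continuous at $x$.
\end{lemma}

\begin{proof}
We may assume that $n^0$ is continuous at $x$, and that $x$ is a density point of $\{W_{s,s'}=0\}$ for all rational $s<s'$ with $W_{s,s'}(x)=0$. For such $s,s'$ and $W=W_{s,s'}$ we have two rules.

(R1) \textit{If $1-n(s)\ge3\Lambda(s'-s)$ near $x$, then $W=0$ near $x$.} Indeed, $1-n(s')\le\Lambda(s'-s)$ on $\{W>0\}$, so $\Delta W\ge\Lambda(s'-s)\one_{\{W>0\}}$ near $x$. We conclude by Lemma~\ref{ell}(iii) and (i).

(R2) \textit{If $s>0$ and $g(x,\cdot)<0$ on $[s,s']$, then $\{x\}\times(s,s')$ does not meet $\overline\Oc$.} Near this segment, $\Delta p\ge f\one_{\Oc}$ for a constant $f>0$. So $W$ is subharmonic, and $\sup_{B_r(x)}W=O(r^7)$ by Lemma~\ref{ell}(iii). If $(x,t)\in\overline\Oc$, Lemma~\ref{ell}(i) gives $y\in B_r(x)$ and $t'$ close to $t$ with $p(y,t')\ge r^2/C$. Since $A$ is $\frac12$-H\"older, $W(y)\ge r^6/C$, a contradiction.

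Let $N=n(x,\cdot)$ and $\theta=\theta(x,t_0)<t_0$, with $\theta=0$ if $x$ has never been in $\Oc$. Suppose that a rational $s_0\in[\theta,t_0)$ satisfies
\begin{equation}\label{gap}
\Big(\limsup_{y\to x}n(y,s_0)\Big)\exp\int_{s_0}^tg(x,\cdot)<1\qquad\text{for all }t\in[s_0,t_0].
\end{equation}
Then, for each $s<t_0$, finitely many applications of (R1) show that $W_{s_0,s}=0$ near $x$.

If $\sup_{(\theta,t_0]}N<1$, then $x$ has never been in $\Oc$ and \eqref{gap} holds with $s_0=0$. Thus $n(s)=n^0\exp\int_0^sg$ near $x$, and we are done.

Otherwise, let $1-\eta\in(N(t_0),1)$ be a regular value of the $C^1$ function $N$ on $(\theta,t_0)$, and let $s_\eta$ be the last time before $t_0$ at which it is taken. Then $g(x,s_\eta)<0$. By (R2), $p=0$ near $\{x\}\times[s_\eta,s_0]$ for some rational $s_0>s_\eta$. The left-hand side of \eqref{gap} is then at most $N(t)/(1-\eta)<1$. Hence $\{x\}\times[s_\eta,t_0)$ does not meet $\overline\Oc$, and
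\[
\limsup_{y\to x}n(y,s)\le\frac{N(s)}{1-\eta}\qquad\text{for }s_\eta<s<t_0 .
\]
By Sard's theorem we can let $\eta\downarrow0$, and $s_\eta$ decreases. This gives upper semicontinuity.

For the lower bound we use \eqref{formula}. Since $\Oc$ is open, $\liminf_{y\to x}\theta(y,s)\ge\theta$, and $\exp\int_\sigma^sg(x,\cdot)\ge N(s)$ for all $\sigma\in[\theta,s]$. Points $y$ which have never been in $\Oc$ accumulate at $x$ only if the same is true of $x$. For them we use the continuity of $n^0$.
\end{proof}

\paragraph*{Proof of Theorem~\ref{T1}.}
Only the inclusions remain. By Lemma~\ref{dust}, for a.e.\ $x$, each time $t$ with $n(x,t)<1$ and $(x,t)\in\overline\Oc$ is isolated from the left among such times. There are countably many of them, so $\overline\Oc\subset\{n=1\}$ a.e.

The absolutely continuous part of $\partial_tn$ vanishes a.e.\ on $\{n=1\}$. Since $\mu$ is singular, \eqref{mu} gives $g=0$ a.e.\ on $\{n=1\}\setminus\Oc$. Under \eqref{N} we have $c=c_*$, and thus $\partial_tc-\Delta c=0$, a.e.\ on this set. There the nutrient equation reduces to $H(c_*)=(c_B-c_*)K(0)$. So the set is null. \qed

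\section{Stronger a priori estimates on $p$}\label{sec:strong}

This section contains the proof of Theorem~\ref{T2}.

\paragraph*{Curvature of the level sets.}
Write $v^z=v(\cdot+z)$ for $z\in\R^d$. Kato's inequality for \eqref{pme} passes to the limit and shows that
\[
\Delta|p^z-p|+|(nG)^z-nG|-\partial_t|n^z-n|
\]
is a nonnegative measure. Integrating over $Q_T$, we see that its mass is at most $C|z|$. On a compact subset of $\Oc$ we have $n^z=n$ for small $z$, so the mass of $\Delta|p^z-p|$ on this subset is at most $C|z|$, with $C$ independent of the subset. We divide by $|z|$, let $z\to0$ in a fixed direction, and average over directions. It follows that $\Delta|\nabla p|$ is a finite measure on $\Oc\cap Q_T$.

Set $m=|\nabla p|$, and $\xi=\nabla p/m$ where $m>0$. For each $t$, $\pi_t=\Delta m+|\nabla G|$ is a nonnegative measure on $\Oc(t)$, by Kato's inequality for $\nabla p(t)$. We have shown that
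\[
\Ec(t):=1+\pi_t(\Oc(t))+\int_{\Oc(t)}\big(m+|\nabla G|\big)\quad\text{belongs to }L^1(0,T).
\]
Where $m>0$, the scalar product of $\Delta(m\xi)=-\nabla G$ with $\xi$ gives $\Delta m=m|\nabla\xi|^2-\xi\cdot\nabla G$. Hence $\int_{\Oc(t)}m|\nabla\xi|^2\le\Ec(t)$, which is the first part of \eqref{curv}. We also have
\begin{equation}\label{id}
D^2p=\xi\otimes\nabla m+m\nabla\xi,\qquad\nabla m=(\Delta p-m\diver\xi)\,\xi+m(\xi\cdot\nabla)\xi .
\end{equation}
Since $D^2p=0$ a.e.\ on $\{m=0\}$, it follows that $\int_{\Oc(t)}|D^2p|\le C\Ec(t)$.

From now on we fix $t$ with $\Ec=\Ec(t)<\infty$ and $p(t)^2\in H^2$. For $\chi=\min(1,|p-\eta|_+/\eta)$, the field $\chi\nabla p$ is in $W^{1,1}(\R^d)$, and $\int|\nabla\chi||\nabla p|=\int\chi G\le C$. Letting $\eta\to0$ gives $\|\nabla p(t)\|_{BV}\le C\Ec$. This completes the proof of \eqref{curv}.

\paragraph*{Perimeter in space.}
Let $B\times I\Subset Q^*$, with $B$ a ball and $I$ an interval containing $t$, and let $0\le\zeta\in C_c^\infty(B)$. We claim that, for $0<\lambda<1$,
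\begin{equation}\label{strip}
\frac1\lambda\int_{\{0<p<\lambda\}}\zeta|\nabla p|\le C\Ec,\qquad\text{and}\qquad
\int_{\{0<p<\lambda\}}\zeta\le C\Ec\sqrt\lambda\quad\text{if }B\times I\subset Q^-,
\end{equation}
with $C$ independent of $t\in I$. Set $M=8\Lambda$, $\eps^2=2M\lambda$ and $\omega^2=m^2+\eps^2$. For $0<\eta<\eps^2$ let
\[
\phi=\min\Big(1,\frac{M|p-\eta|_+}{\omega^2}\Big),\qquad\chi=\min\Big(1,\frac{|p-\eta|_+}\lambda\Big),\qquad S=\{0<\phi<1\}.
\]
We integrate by parts in $\Oc(t)$ with bounded test functions that vanish on $\{p\le\eta\}$. No boundary term appears. To see this, insert the compactly supported factor $\min(1,p_\delta/\eta)$, with $p_\delta$ from \eqref{pdelta}. On $\{p>\eta\}$ this factor tends to $1$ pointwise, its gradient tends to $0$ weakly in $L^2$, and $D^2p\in L^2$.

Let $Z=\nabla m+g\xi$. By \eqref{id}, $|Z|\le Cm|\nabla\xi|+Cp$. Since $p\le C\omega^2$ on $S$, we have $\int_S\frac m{\omega^2}|Z|^2\le C\Ec$. With $\sigma=-\sign g$ we compute, on $S$,
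\begin{gather*}
\nabla\phi=\frac m{\omega^2}\,(M\xi-2\phi\nabla m),\\
\sigma\nabla\phi\cdot\nabla m\ge\frac m{\omega^2}\big(M|g|-M|Z|-4g^2-4|Z|^2\big)\ge\frac m{\omega^2}\big(2\Lambda|g|-C|Z|^2\big).
\end{gather*}
On the other hand, $\int\zeta\nabla\phi\cdot\nabla m=-\int\zeta\phi\,\Delta m-\int\phi\nabla\zeta\cdot\nabla m$ is at most $C\Ec$ in absolute value. Therefore
\begin{equation}\label{key}
\int_S\zeta\frac m{\omega^2}\big(1+|\nabla m|^2\big)+\int\zeta|\nabla\phi|\le C\Ec .
\end{equation}
The field $X=m\nabla p/\omega^2$ satisfies $|X|\le1$ and
\[
|\diver X|\le\frac{2m}{\omega^2}|\nabla m|+C\frac{m^2}{\omega^2}|\nabla\xi|,\qquad\frac{m^2}{\omega^2}|\nabla\xi|\le\frac m{\omega^2}+m|\nabla\xi|^2 .
\]
We test $\diver X$ with $\zeta(1-\phi)\chi$, which vanishes outside $S$. Since $\phi\le\frac12$ on $L=\{\eta<p<\eta+\lambda\}$, \eqref{key} gives $\frac1\lambda\int_L\zeta m^3/\omega^2\le C\Ec$. As $m=m^3/\omega^2+2M\lambda\,m/\omega^2$, the first part of \eqref{strip} follows when $\eta\to0$.

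In $Q^-$ we have $\Delta p\ge|g|$ on $\Oc(t)$, and we use the same test function in the identity
\[
\diver\frac{\nabla p}\omega=\frac{\eps^2}{\omega^3}\Delta p+\frac{m^3}{\omega^3}\diver\xi .
\]
The term containing $\nabla\chi$ has a favorable sign, so $\int_L\zeta\chi\,\eps^2/\omega^3\le C\Ec$. Since $1\le3\eps^3/\omega^3+m/\eps$, letting $\eta\to0$ gives $\int_{\{\lambda/4<p<\lambda\}}\zeta\le C\Ec\sqrt\lambda$. A dyadic summation completes the proof of \eqref{strip}.

Since $\min(p/\lambda,1)\to\one_\Oc$, the first part of \eqref{strip} shows that $\nabla_x\one_\Oc$ is a Radon measure in $Q^*$.

\paragraph*{Variation in time.}
We use a comparison principle for barriers whose support does not move.

\begin{lemma}\label{comp}
Let $B$ be a bounded open set, and let $q\in H^1(B)\cap C(B)$ satisfy $q\ge0$ and $\Delta q\in L^2(B)$. Let $\lambda$ be positive and continuous on $[s,s']$, and set $U(t)=|\lambda(t)q-p(t)|_+$. Assume that $n(s)=1$ a.e.\ in $D=\{q>0\}$ and that, for a.e.\ $t\in(s,s')$,
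\[
U(t)\in H^1_0(B),\qquad\lambda\Delta q+G>0\quad\text{a.e.\ in }\{U(t)>0\}.
\]
Then $p\ge\lambda q$ everywhere in $B\times(s,s']$.
\end{lemma}

\begin{proof}
We test $\Delta(\lambda q-p)$ with $\min(U/\eps,1)\le\one_D$ and let $\eps\to0$. This gives
\[
\int_{\{U>0\}}\big(\lambda\Delta q+G\one_{\Oc(t)}\big)\le\mu_t(D).
\]
The set $D\setminus\Oc(t)$ is contained in $\{U>0\}$, and $G=g$ on it. By \eqref{mu},
\[
\frac d{dt}\int_D(1-n)\le-\int_{\{U>0\}}(\lambda\Delta q+G)+\Lambda\int_D(1-n).
\]
By Gronwall's lemma $n=1$ in $D$, and then $U=0$ a.e. The inequality holds everywhere because the functions $\bar p_\delta$ are continuous.
\end{proof}

Fix $0<s<t$, and let $\bar k=\int_s^tk$ and $G_s=G(p(s),c(s))$. Let $q\in H^1_0(\Oc(s))$ solve the obstacle problem
\[
q\ge0,\qquad\Delta q=(\bar k-G_s)\one_{\{q>0\}},\qquad\bar k-G_s\ge0\ \text{ a.e.\ in }\{q=0\}.
\]
It is continuous in $\Oc(s)$, and $q\le p(s)$ by the maximum principle. If $\sigma\in(s,t)$ and $p(\sigma)<q$, then $G(p(\sigma),c(\sigma))\ge G(p(s),c(\sigma))>G_s-\bar k$. So Lemma~\ref{comp} applies with $\lambda=1$, and $p(t)\ge q$.

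The function $v=p(s)-q\in H_0^1(\Oc(s))$ is nonnegative, so $\int_{\{v>0\}}\Delta v\le0$. We have $\Delta v=-\bar k+(\bar k-G_s)\one_{\{q=0\}}$. On $\Oc(s)\cap\{q=0\}$, moreover, $v>0$ and $\bar k-G_s\ge|g(s)|_-$. Hence
\[
\int_{\Oc(s)\setminus\Oc(t)}|g(s)|_-\le\int_s^t\!\!\int_{\Omega_T}k .
\]
This bounds the negative variation of $t\mapsto\one_{\Oc(t)}$ locally in $Q^-$, and thus also its total variation. In $Q^+$ we have $\one_\Oc=\one_{\{n=1\}}$ a.e.\ by Theorem~\ref{T1}, and this function is nondecreasing in time by \eqref{mu}. So $\partial_t\one_\Oc$ is a Radon measure in $Q^*$, nonnegative in $Q^+$. Theorem~\ref{T2} is proved. \qed

\section{Velocity law}\label{sec:law}

We use the theory of one-dimensional sections of $BV$ functions \cite[Section 3.11]{AFP}. For a.e.\ $x$, the function $\one_\Oc(x,\cdot)$ is, up to a null set, locally piecewise constant in $\{g(x,\cdot)\ne0\}$. Its jumps lie on $\partial^*\Oc$, and the traces of $n$ there are the one-sided limits in time. By the area formula, a property of Lebesgue-a.e.\ $x_0$ holds at $\Hc^d$-a.e.\ $(x_0,t_0)\in\Gamma^*\cap\{V\neq0\}$.

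In particular, a.e.\ on $\{V<0\}$ we have $g<0$, and $n^e=1$ because $n$ has no downward jump. By \eqref{formula}, the singular part of $\partial_tn(x,\cdot)$ in $\{g\ne0\}$ consists of the jumps at the times when $x$ enters $\Oc$. Thus
\begin{equation}\label{mujump}
\mu=(1-n^e)\,|\partial_t\one_\Oc|_+\qquad\text{in }Q^* .
\end{equation}
For a.e.\ $t$ we have $\nabla p(t)\in BV$, so $\mu_t$ does not charge $\Hc^{d-1}$-null sets. Hence, in $Q^*$, $\mu$ is concentrated on $\Gamma^*$, where $\partial_t\one_\Oc=V\,d\Hc^{d-1}dt$. This proves \eqref{flux}.

\paragraph*{Proof of the expansion \eqref{law}.}
Let $(x_0,t_0)\in\Gamma^*$ be a point where the traces of $n$ exist and $t_0$ is a Lebesgue point of $a$. Set $p_r(x,t)=p(x_0+rx,t_0+rt)/r$, and let $n_r$ and $\Oc_r$ be the rescaled density and positivity set. In $L^1_{loc}$,
\[
\one_{\Oc_r}\to\one_{\{x\cdot\nu<Vt\}},\qquad n_r\to n^e+(1-n^e)\one_{\{x\cdot\nu<Vt\}} .
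\]
Along a subsequence, $n_r(t)$ converges for a.e.\ $t$. Let $s<t$ be two such times and $W^r=\int_s^tp_r$. For a ball $B\Subset\{x\cdot\nu>\max(Vs,Vt)\}$, De Giorgi's blow-up theorem gives
\begin{equation}\label{vert}
|B\cap\{W^r>0\}|\le\frac{|\Oc_r\cap(B\times(s,t))|}{t-s}+|\partial_t\one_{\Oc_r}|(B\times(s,t))\longrightarrow0 .
\end{equation}
So $W^r\ge0$ has zeros in $B$, and $\Delta W^r=n_r(t)-n_r(s)+O(r)$ is bounded. By Harnack's inequality, $W^r$ is compact in $C^1_{loc}$. Any limit has the same Laplacian as $\int_s^tp_0$, where $p_0=(1-n^e)V|Vt-x\cdot\nu|_+$, and both vanish in $B$. By unique continuation they coincide.

Finally, $p_r+(A(t_0+rt)-A(t_0))/r$ is nondecreasing in $t$, and the second term tends to $a(t_0)t$ locally uniformly. So $p_r(t)$ lies, up to a small error, between its averages over short time intervals before and after $t$. Since $p_0$ is continuous, $p_r\to p_0$ locally uniformly. This is \eqref{law}. \qed

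\paragraph*{The density jumps on the advancing front.}
We show that $n^e<1$ a.e.\ on $\{V>0\}$. In $Q^-$ this follows from \eqref{formula}, since each entry is preceded by an interval on which $p=0$.

In a cylinder $B\times[s,s']\subset Q^+$, almost every point enters $\Oc$ at most once. Let $Y\subset B$ be the set of points which enter with $n^e=1$, so that $\mu(Y\times(s,s'))=0$. If the claim fails, there is such an entry point $(x_0,t_0)$ where $V>0$, \eqref{law} holds, $Y$ has density one, and $n(s)\in BV$ is differentiable in the $L^1$ sense \cite[Theorem 3.83]{AFP}. By \eqref{formula},
\[
n(x_0,s)\exp\int_s^{t_0}g(x_0,\cdot)=1,\qquad n(y,t)\ge\min\Big(1,\,n(y,s)\exp\int_s^tg(y,\cdot)\Big).
\]
Thus $1-n(y,t_0-r)\le C(r+|n(y,s)-n(x_0,s)|)$ in $B_{2r}(x_0)$, and
\[
\mu\big(B_{2r}(x_0)\times(t_0-r,t_0)\big)\le\int_{B_{2r}(x_0)\setminus Y}\big(1-n(t_0-r)\big)=o(r^{d+1}).
\]
In this cylinder $G\ge g(x_0,t_0)/2$, by \eqref{law}. The function $W=W_{t_0-r,t_0}$ solves $\Delta W=\int(\mu_t-G\one_\Oc)\,dt$, and by \eqref{vert} it vanishes on a fixed fraction of $B_r(x_0)$. Lemma~\ref{ell}(ii) gives $\int_{B_r(x_0)}W=o(r^{d+3})$. Testing the equation with a cut-off function, we find that $\Oc$ has measure $o(r^{d+1})$ in $B_{r/2}(x_0)\times(t_0-r,t_0)$. This contradicts the convergence of $\Oc_r$ to $\{x\cdot\nu<Vt\}$.

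\section{Regularity of the advancing front}\label{sec:adv}

We begin with a lemma which is also used for the receding front.

\begin{lemma}[Filling a ball]\label{ball}
Let $B$ be a ball of radius $\rho$. Set $\varphi(t)=\fint_{\partial B}p(t)$ and $h(t)=\|1-n(t)\|_{L^\infty(B)}$.
\begin{enumerate}
\item[(i)] If $\int_s^t\varphi\ge2^d\rho^2\big(h(s)+\Lambda(t-s)\big)$, then $h(t)\le\Lambda(t-s)$.
\item[(ii)] If $\varphi\ge2^{d+2}\Lambda\rho^2$ on $(s,t)$ and $\int_s^t\varphi>2^{d+2}\rho^2h(s)$, then $h=0$ on some interval $[t',t]$ with $t'<t$.
\item[(iii)] If $h(s)=0$, and $\varphi\ge2^{d+3}\Lambda\rho^2$ on $(s,t)$ outside a set of measure at most $\ell$, with $\ell>0$, then $h(t)\le8\Lambda\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Center $B$ at the origin. By \eqref{W} and Poisson's formula,
\[
W_{s,t}(x)\ge\Big(1-\frac{|x|^2}{\rho^2}\Big)\Big(2^{-d}\int_s^t\varphi-\frac{\rho^2}{2d}\big(h(s)+\Lambda(t-s)\big)\Big)>0\qquad\text{in }B .
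\]
So each point of $B$ lies in $\Oc$ at some time in $(s,t)$, and we use $\partial_tn\ge-\Lambda$.

(ii) Choose $t_j\uparrow t$ with $t_0=s$ and $\int_{t_j}^t\varphi=2^{-j}\int_s^t\varphi=:2^{d+2}\rho^2h_j$. Then $\int_{t_j}^{t_{j+1}}\varphi=2^{d+1}\rho^2h_j$ and $\Lambda(t_{j+1}-t_j)\le h_j/2$. By (i) and induction, $h(t_j)\le h_j$, so $h(t)=0$. The hypotheses also hold at slightly earlier final times.

(iii) Let $t_j=t-2^{-j}(t-s)$ and $L_j=t_{j+1}-t_j$. As long as $L_j\ge2\ell$, (i) propagates the bound $h(t_j)\le2\Lambda L_j$ to $j+1$. For the first $j$ with $L_j<2\ell$ we get $h(t)\le h(t_j)+2\Lambda L_j\le8\Lambda\ell$.
\end{proof}

We say that a function $v$ is \textit{$\eps$-flat} in $B_\rho(y)$ if, for some unit vector $e$,
\[
\Big|v(x)-\tfrac12|(x-y)\cdot e|_+^2\Big|\le\eps\rho^2\qquad\text{in }B_\rho(y).
\]

\paragraph*{Proof of Theorem~\ref{T3}(b).}
Let $(x_0,t_0)$ be a point where $V>0$, \eqref{law} holds, $n^e=n(x_0,t_0)<1$, and Lemma~\ref{dust} applies. Let $s$ be given by that lemma, and let $\Theta(y)=\inf\{t>s;\ y\in\Oc(t)\}$. Then $\liminf_{y\to x_0}\Theta(y)\ge t_0$. We set
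\[
w(x,t)=\frac{W_{s,\,t_0+rt/V}(x_0+rx)}{(1-n^e)r^2},\qquad\tilde p(x,t)=\partial_tw=\frac{p(x_0+rx,t_0+rt/V)}{(1-n^e)Vr}.
\]
Below, $o(1)$ refers to $r\to0$ and is uniform on bounded sets of the rescaled variables.

\textit{Step 1: flatness at all scales.} In the original variables, a.e.\ on $\{W_{s,t}>0\}$,
\begin{equation}\label{F}
\Delta W_{s,t}=n(t)-n(s)\exp\Big(\int_s^\Theta g\Big)-\int_\Theta^tnG,\qquad1-n(t)\le\Lambda(t-\Theta).
\end{equation}
Since $n(s)$ is continuous at $x_0$, we deduce that
\[
\Delta w=(1+o(1))\one_{\{w>0\}},\qquad n=1-o(1)\ \text{ on }\{w>0\}.
\]
As $w(0,t)=0$ for $t<0$, Harnack's inequality and \eqref{law} show that $w$ is locally uniformly Lipschitz. In $\{x\cdot\nu>t\}$ the density tends to $n^e<1$ in measure, so $w\to0$ there. With \eqref{law}, this gives
\[
w\to\tfrac12|t-x\cdot\nu|_+^2,\qquad\tilde p\to|t-x\cdot\nu|_+\qquad\text{locally uniformly.}
\]
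By Lemma~\ref{ell}(i), $w=0$ where $x\cdot\nu\ge t+o(1)$. In particular $w(-3)=0$ in $B_2$. Fix a small $\eps>0$. By Lemma~\ref{flat}, for small $r$, the function $w(t)$ is $\eps$-flat in $B_\rho(y)$ for all $|t|\le3$, $y\in B_2\cap\partial\{w(t)>0\}$ and $\rho\le1$.

\textit{Step 2: the pressure is positive wherever $w$ is.} This is not automatic, since $g$ may be negative. Let $\vartheta=\vartheta(d)$ be small and $\eps\ll\vartheta^2$. Set $\rho_j=\vartheta^j$, $r_1=2$ and $r_{j+1}=r_j-10\rho_j>1$. We claim that, for small $r$ and all $j\ge1$,
\begin{equation}\label{ind}
\tilde p\ge\rho_j^{3/2}\qquad\text{in }\{w\ge\rho_j^2\}\cap\big(B_{r_j}\times[-3,3]\big).
\end{equation}
For $j=1$ this follows from Step 1. Assume \eqref{ind}, write $\rho=\rho_j$, and let $x\in B_{r_{j+1}}$ with $w(x,t)\ge\vartheta^2\rho^2$. Choose $t'<t$ with $w(x,t')=\frac12\vartheta^2\rho^2$, and let $y$ be a point of $\partial\{w(t')>0\}$ nearest to $x$. By Step 1, $y\in B_2$ and $|x-y|\le2\vartheta^2$.

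The ball of center $x$ through $y$ lies in $\{w(t')>0\}$. So flatness at scale $4|x-y|$ and Lemma~\ref{ell}(i) give $w(x,t')\ge|x-y|^2/4$, and $|x-y|\le2\vartheta\rho$. If $e$ is the direction of flatness in $B_{4\rho}(y)$, then $(x-y)\cdot e\ge\frac34\vartheta\rho$. Consider the ball
\[
B=B_\rho\big(x+(1-\vartheta/2)\rho e\big)\subset B_{r_j},
\]
which contains $x$ at distance $\vartheta\rho/2$ from its boundary. By flatness, $w(t')>0$ in $B$, and $w(t')\ge\rho^2$ on a fixed fraction of $\partial B$. Since $w$ is nondecreasing in time, \eqref{ind} gives
\[
\fint_{\partial B}\tilde p(\sigma)\ge c_d\,\rho^{3/2}\qquad\text{for }t'\le\sigma\le t .
\]
The function $w(t)-w(t')\ge0$ has Laplacian $o(1)$ in $B$ and is at least $\frac12\vartheta^2\rho^2$ at $x$. Hence its average on $\partial B$ is at least $c(\vartheta)\rho^2$.

We now apply Lemma~\ref{ball}(ii) in the original variables, where the radius is $r\rho$. We have $\varphi\ge r\rho^{3/2}/C$, $\int\varphi\ge(r\rho)^2/C$, and $h=o(1)$ at the initial time. So the hypotheses hold for small $r$, independently of $j$, and $B$ is saturated on a time interval ending at $t$. On this interval $|\Delta\tilde p|\le Cr$ in $B$. Poisson's formula, applied to time averages, yields
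\[
\tilde p(x,t)\ge\frac\vartheta2\big(2^{-d}c_d\,\rho^{3/2}-Cr\rho^2\big)\ge(\vartheta\rho)^{3/2},
\]
if $\vartheta$ and then $r$ are small. This proves \eqref{ind}.

\textit{Step 3: conclusion.} By \eqref{ind}, $\partial_tw\ge w^{3/4}/C$ in $B_1\times[-3,3]$. So $\Oc$ coincides with $\{w>0\}$ in this cylinder. By Step 1 and Lemma~\ref{ell}(i), its sections have $C\sqrt\eps$-Reifenberg flat boundaries.

Assume finally that $n^e=0$ and $x_0\notin\supp n^0$. Near $x_0$, \eqref{formula} shows that $n(s)$ is either $0$ or at least $e^{-\Lambda s}$, so it vanishes by continuity. Then \eqref{F} becomes
\[
\Delta W_{s,t}=F\one_{\{W_{s,t}>0\}},\qquad F=1-\int_{\min(\Theta,t)}^tG(p,c).
\]
If $\Theta(y)<\sigma=\min(\Theta(x),t)$, then $W_{s,\sigma}(x)=0$. Step 2 and Harnack's inequality give
\[
(\sigma-\Theta(y))^4\le CW_{s,\sigma}(y)\le C|x-y|^2 .
\]
So $\min(\Theta,t)$ is H\"older continuous. The pressure is H\"older continuous in $x$, uniformly in time, by Lemma~\ref{ell}(iv) at boundary points and interior estimates. Hence $F$ is H\"older continuous, and fact (O2) of Appendix~\ref{app} concludes the proof. \qed

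\section{Regularity of the receding front}\label{sec:rec}

Let $(x_0,t_0)\in\Gamma^*$ with $V<0$ and $f_0=-g(x_0,t_0)>0$. We choose coordinates with $\nu=-e_1$. We evaluate the functions
\[
\frac p{f_0r^2},\qquad\frac\psi{f_0|V|r},\qquad\frac{rk}{f_0|V|},\qquad c
\]
at $(x_0+rx,t_0+rt/|V|)$, and keep the names $p,\psi,k,c$ for the results. We also set $\Fc(q,x,t)=-G(f_0r^2q,c(x,t))/f_0$. With $\Oc$ and $\mu$ rescaled accordingly,
\[
\Delta p=\Fc(p,x,t)\one_\Oc+\mu_t,\qquad\partial_tp\ge-\psi,\qquad\Delta\psi\ge-k .
\]
By Theorem~\ref{T1}, $\psi=0$ a.e.\ on $\{p=0\}$. On bounded sets, as $r\to0$, and using \eqref{ct},
\begin{equation}\label{Fc}
\Fc\to1,\qquad0\le\partial_q\Fc\le Cr^2,\qquad|\partial_t\Fc|\le k,\qquad\partial_t\Fc\ge-Cr .
\end{equation}
The next two propositions hold for $\Hc^d$-a.e.\ such point $(x_0,t_0)$.

\begin{prop}[Quadratic blow-up]\label{blow}
There is $C_1\ge1$ with the following property. For every $R\ge10$, along a sequence $r\to0$, we have $p\to\frac12|x_1-t|_+^2$ uniformly in $B_{2R}\times[-2,2]$. In this cylinder,
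\begin{equation}\label{psib}
\psi(x,t)\le C_1|x_1-t|_++E(t),\qquad\|k(t)\|_{L^{2d}(B_{2R})}\le E(t),\qquad\text{with }\|E\|_{L^1(-2,2)}\to0 .
\end{equation}
\end{prop}

\begin{prop}[Many regular times]\label{times}
There are $R$ and $\tau\in(0,\frac1{10})$ such that, for small $r$ in the above sequence, $p(t)$ is continuous with bounded Laplacian in $B_{1/2}$ for a set of times $t\in[0,\tau]$ of measure at least $\tau/(16C_1)$.
\end{prop}

\paragraph*{Proof of Theorem~\ref{T3}(a).}
Let $\mathcal R$ be the set of $(x,t)\in\Gamma^*$ such that, near $x$, the function $p(t)$ is continuous and has bounded Laplacian. It is a Borel set: by Dini's theorem, continuity of $p(t)$ amounts to locally uniform convergence of $\bar p_\delta(t)$.

For almost every time in Proposition~\ref{times}, the relative isoperimetric inequality bounds $\Hc^{d-1}(\Gamma^*(t)\cap B_{1/2})$ from below by a positive constant. Thus $\mathcal R$ has positive upper $\Hc^d$-density at a.e.\ point of $\{V<0\}$. But a Borel set of locally finite $\Hc^d$ measure has density zero at $\Hc^d$-a.e.\ point of its complement. Hence a.e.\ point $(x_0,t_0)$ with $V<0$ belongs to $\mathcal R$.

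Near $x_0$ we then have, in the original variables, $p(t_0)\in C^{1,\alpha}$ and $\Delta p=-G\one_{\{p>0\}}$, where $-G$ is positive and of class $C^{1,\alpha}$ for all $\alpha<1$. We may assume that $x_0\in\partial^*\Oc(t_0)$, so that $\{p(t_0)=0\}$ has density $\frac12$ at $x_0$. We conclude by fact (O2). \qed

\paragraph*{Proof of Proposition~\ref{blow}.}
\textit{Step 1: the tissue near $x_0$ is almost saturated.} In this step we use the original variables. There is $t_1<t_0$ such that $\{x_0\}\times[t_1,t_0]\subset Q^-$, $(x_0,t_1)\in\Oc$, and $p(x_0,\cdot)>0$ a.e.\ on $(t_1,t_0)$. By the second part of \eqref{strip} and Fatou's lemma, for a.e.\ $x_0$ there is a sequence $\rho\to0$ such that
\[
\big|\{t\in(t_1,t_0);\ p(x_0,t)<2^{d+3}\Lambda\rho^2\}\big|\le C\rho .
\]
For small $\rho$, the ball $B_\rho(x_0)$ lies in $\Oc(t_1)$, and $\fint_{\partial B_\rho(x_0)}p(t)\ge p(x_0,t)$ because $p$ is subharmonic in $Q^-$. By Lemma~\ref{ball}(iii), $1-n\le C\rho$ in $B_\rho(x_0)\times[t_1,t_0]$.

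\textit{Step 2: time integrals.} Take $r=\rho/(20R)$ and rescale. Since $\partial_tn\ge-\Lambda$, we have $1-n\le C_Rr$ in $B_{20R}\times(-3,3)$. By \eqref{W}, the functions $\int_s^tp$ have bounded Laplacian there. By \eqref{mujump}, the rescaled measure $\mu$ is at most $C_R|\partial_t\one_\Oc|_+$. Its mass tends to zero, because $V<0$ and points of $\partial^*\Oc$ are Lebesgue points of the normal. Also $\Fc(p,x,t)\to1$, by \eqref{law}. So $\Delta\int_s^tp\to\int_s^t\one_{\{x_1>\sigma\}}d\sigma$. As in Section~\ref{sec:law}, \eqref{vert} and unique continuation give
\begin{equation}\label{intconv}
\int_s^tp\to\int_s^t\tfrac12|x_1-\sigma|_+^2\,d\sigma\qquad\text{locally uniformly in }B_{20R}.
\end{equation}

\textit{Step 3: the bound on $\psi$.} We have $\|k(t)\|_{L^{2d}(B_{20R})}\le Cr^{1/2}a(t_0+rt/|V|)$, which tends to zero in $L^1(-3,3)$ when $t_0$ is a Lebesgue point of $a$. Below, $E$ denotes various functions tending to zero in $L^1(-3,3)$.

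Before rescaling, $\varsigma=\Delta\psi+k$ is a nonnegative Radon measure in space-time. Up to a null set, $\Gamma^*$ is covered by countably many $C^1$ hypersurfaces $\mathcal M$ with the same tangent planes. We differentiate $\varsigma$ with respect to $\Hc^d\llcorner\mathcal M$. At a.e.\ point there is $C$ such that the positive part of $\varsigma-C\Hc^d\llcorner\mathcal M$ has mass $o(r^d)$ in the ball of radius $r$. After rescaling, since $V$ is finite, this gives
\[
(\Delta\psi(t)+k(t))(B_{16R})\le CR^{d-1}+E(t),
\]
with $C$ independent of $R$. By \eqref{vert}, $\psi(t)$ vanishes on a fixed fraction of $B_{8R}$ for a.e.\ $|t|<3$. Lemma~\ref{ell}(ii) and $\Delta\psi\ge-k$ give $\psi\le CR+E(t)$ in $B_{6R}$.

With this lower bound on $\partial_tp$, \eqref{intconv} implies that $p$ converges uniformly in $B_{5R}\times[-2,2]$. By Lemma~\ref{ell}(i), $p$ and $\psi$ vanish in $B_{4R}\cap\{x_1\le t-o(1)\}$. We compare $\psi(t)$, in a half-ball of radius $3R$, with the potential of $k$ plus the harmonic function equal to $0$ on the flat part and to $CR+E(t)$ on the spherical part. This gives \eqref{psib}. \qed

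\paragraph*{Proof of Proposition~\ref{times}.}
Let $\eps_*$ be the constant of Appendix~\ref{app}. Let $\kappa,\eta$ be given by Lemma~\ref{flat} for $\eps=\eps_*/4$, and $\alpha$ by Lemma~\ref{ell}(iv) for the fraction $8^{-d}$. Fix $N$ with $\alpha(N-1)>d+2$, and set
\begin{gather*}
\rho_j=\frac{\kappa^j}{100},\qquad r_0=1,\qquad r_{j+1}=r_j-10\rho_j>\tfrac12,\qquad b_j=c_0\rho_j^{d+2},\\
\ell_j=\ell_0\kappa^{Nj},\qquad m_j=\ell_j^4,\qquad\omega_j=(\ell_j/\rho_{j+1})^\alpha .
\end{gather*}
Then $\sum_j\omega_j/b_{j+1}\le C\ell_0^\alpha$. By Lemma~\ref{ell}(i), we can fix $c_0=c_0(d)$ such that, for $v\ge0$ and $\delta>0$,
\begin{equation}\label{dead}
\Delta v\ge\frac\delta4\one_{\{v>0\}}\ \text{ in }B_{r_j-3\rho_j},\quad\int_{B_{r_j-3\rho_j}}v\le b_j\delta\quad\Longrightarrow\quad v=0\ \text{ in }B_{r_{j+1}} .
\end{equation}
We choose first $R$ and $\tau$, then $\ell_0$, and finally $r$. Constants $C$ depend only on $d$ and $C_1$.

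For $t_*\in[0,\tau]$ and $t\in[-2,t_*)$ we write
\[
P=p(t_*),\qquad\delta=t_*-t,\qquad\lambda=1+\delta/2\le3,\qquad U_t=|\lambda P-p(t)|_+ .
\]
The factor $\lambda$ is borrowed from the classical proof of directional monotonicity for the obstacle problem, see \cite{Ca98,PSU}. By \eqref{Fc}, for small $r$ and $x\in B_1$,
\begin{equation}\label{gain}
\lambda\Fc(q,x,t_*)-\Fc(q',x,t)\ge\delta/4\qquad\text{if }0\le q\le1,\ 0\le q'\le\lambda q .
\end{equation}
We say that $t_*$ is \textit{$j$-good} if
\begin{enumerate}
\item[(A$_j$)] $U_t\le m_j$ a.e.\ in $B_{r_j}$, for all $t\in[-2,t_*)$;
\item[(B$_j$)] $\int_{B_{r_j}}U_t\le b_j\delta$, for all $t\in[-2,t_*)$;
\item[(C$_j$)] $P$ is $\frac12\eps_*$-flat in $B_{\rho_j}(y)$ whenever $y\in B_{r_j-\rho_j}$ and $0<P(y)\le2m_j$.
\end{enumerate}
We shall see that (A) and (C) always pass to the next index, while (B) does so outside a small set of times.

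\medskip
\textit{Step 1: a set of $0$-good times.} For the limit profile $\frac12|x_1-t|_+^2$, the function $U_t$ vanishes in $B_1$. So, for small $\ell_0$ and then small $r$, Proposition~\ref{blow} and Lemma~\ref{ell}(i) give (A$_0$), (C$_0$), and (B$_0$) for $t\le-\tau$. It remains to obtain (B$_0$) for $t>-\tau$.

Let $\mathcal V(z,t)=\Var_{[-\tau,t]}p(z,\cdot)$. The total variation is the net increase plus twice the negative variation. Thus, by \eqref{psib} and for small $r$,
\[
\mathcal V(z,\tau)\le C\tau(|z_1|_++\tau)\qquad\text{in }B_{2R}.
\]
The closure of the half-ball $D=B_R(2\tau e_1)\cap\{x_1>2\tau\}$ lies in $\Oc(t)$ for $|t|\le\tau$. In $D$, the function $v=p(t)-p(t_*)$ satisfies $|\Delta v|\le Cr^2|v|+\int_t^{t_*}k$, with the constant of \eqref{Fc}.

Let $y_0=(1+2\tau)e_1$. The spherical part of $\partial D$ has harmonic measure $O(1/R)$ seen from $y_0$. By odd reflection and Harnack's inequality, the Poisson kernel of this part at $x\in B_1\cap D$ is $(x_1-2\tau)(1+O(1/R))$ times its value at $y_0$. Green's formula therefore gives
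\[
\int_{B_1}\big|v-|x_1-2\tau|_+v(y_0)\big|\le\int|v|\,d\varpi_0+C_R\int_t^{t_*}E\le\Pi_0(t_*)-\Pi_0(t),
\]
where $\Pi_0(t)=\int\mathcal V(\cdot,t)\,d\varpi_0+C_R\int_{-\tau}^tE$. The measure $\varpi_0$ does not depend on $t$ or $t_*$. It has mass $O(R^{-2})$ on the spherical part, $O(1)$ in $\{z_1\le2\tau\}$, and $o(1)$ in $D$. Hence
\[
\Pi_0(\tau)\le C\tau(R^{-1}+\tau)+o(1).
\]
We fix $R$ and $\tau$ so that $4C_1\Pi_0(\tau)/b_0\le\tau/8$ for small $r$, and $\tau^2\ll b_0$.

We now use the argument of Riesz's rising sun lemma. Set
\[
\Psi(t)=p(y_0,t)+\frac t2+2\int_{-\tau}^tE+\frac{4C_1}{b_0}\Pi_0(t),\qquad I_0=\Big\{t_*\in[0,\tau];\ \Psi(t_*)=\inf_{[-\tau,t_*]}\Psi\Big\}.
\]
Since $p(y_0,t)\to\frac12(1+2\tau-t)^2$, we have $\Psi(\tau)\le\inf_{[-\tau,0]}\Psi-\tau/4$. By \eqref{psib}, $\Psi(t)+2C_1t$ is nondecreasing. So the running infimum of $\Psi$ is $2C_1$-Lipschitz, and its right derivative vanishes on $[0,\tau)\setminus I_0$. It follows that $|I_0|\ge\tau/(8C_1)$.

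For $t_*\in I_0$ and $-\tau\le t<t_*$,
\[
\frac\delta2+2\int_t^{t_*}E+\frac{4C_1}{b_0}\big(\Pi_0(t_*)-\Pi_0(t)\big)\le v(y_0)\le2C_1\delta+\int_t^{t_*}E .
\]
Thus $v(y_0)\ge\delta/2$, $\Pi_0(t_*)-\Pi_0(t)\le b_0\delta/2$, and
\begin{equation}\label{E}
\int_t^{t_*}E\le2C_1\delta .
\end{equation}
We have $U_t=|\frac\delta2P-v|_+$, and $P\le|x_1-2\tau|_++3\tau^2$ in $B_1$. Hence $\int_{B_1}U_t\le(C\tau^2+b_0/2)\delta\le b_0\delta$. So every time in $I_0$ is $0$-good. We call $I_j$ the set of times in $I_0$ which are $i$-good for all $i\le j$.

\medskip
\textit{Step 2: approximation by an obstacle problem.} Let $t_*\in I_j$, and let $q\ge0$ solve
\[
\Delta q=\Fc(q,x,t_*)\one_{\{q>0\}}\ \text{ in }B_{r_j},\qquad q-|P-m_j|_+\in H^1_0(B_{r_j}).
\]
The maximum principle gives $P-m_j\le q\le1$. By (A$_j$) we have $\lambda|P-m_j|_+\le p(t)$, so $|\lambda q-p(t)|_+\in H_0^1(B_{r_j})$. Moreover $B_1\subset\Oc(-2)$. By \eqref{gain}, Lemma~\ref{comp} applies, and everywhere in $B_{r_j}$
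\begin{equation}\label{sand}
q\le p(t)\quad\text{for }-2<t\le t_*,\qquad q\le P\le q+m_j .
\end{equation}

Let $y\in B_{r_j-\rho_j}$ with $0<P(y)\le2m_j$. By (C$_j$), $q$ is $\eps_*$-flat in $B_{\rho_j}(y)$. By Lemma~\ref{ell}(i), $P$ exceeds $m_j$ within distance $C\ell_j^2$ of $y$. Within this distance there is thus a point of $\overline{\{q>0\}}$ at which $q\le2m_j$. We apply Lemma~\ref{flat} at this point and move the center back to $y$. For small $\ell_0$ we obtain
\begin{equation}\label{qflat}
q\text{ is }\tfrac13\eps_*\text{-flat in }B_\rho(y)\qquad\text{for }\ell_j\le\rho\le\rho_{j+1}.
\end{equation}
Together with \eqref{sand}, this gives (C$_{j+1}$). It also shows that $q$ vanishes on a ball of radius $\rho/4$ inside $B_\rho(y)$.

\medskip
\textit{Step 3: proof of (A$_{j+1}$).} The function $P-q$ is nonnegative, subharmonic and at most $m_j$. By Lemma~\ref{ell}(i), it vanishes on the concentric balls of radius $\rho/8$. So Lemma~\ref{ell}(iv) gives, for every $y$ as in Step 2,
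\[
P(y)-q(y)\le C\omega_jm_j\le m_{j+1}/10 .
\]
Consequently $U_t\le3P\le m_{j+1}$ in a neighborhood of $\{q=0\}\cap B_{r_j-2\rho_j}$. On the other hand, $\{q>0\}$ is contained in $\Oc(t)\cap\Oc(t_*)$, where both pressure equations hold classically. By \eqref{gain}, $v=|U_t-m_{j+1}|_+$ satisfies the differential inequality in \eqref{dead}. By (B$_j$) it vanishes in $B_{r_{j+1}}$, which is (A$_{j+1}$).

\medskip
\textit{Step 4: the pressure varies little near the front.} Write $\ell=\ell_j$, and divide $[0,\tau]$ into at most $2\tau/\ell^2$ intervals of length at most $\ell^2$. Let $J$ be one of them that meets $I_j$. Choose $\hat t\in I_j\cap J$ with $\hat t\ge\sup(I_j\cap J)-\omega_j\ell^2$. Let $\hat q$ be the function of Step 2 for the time $\hat t$, and $J'=[\hat t-2\ell^2,\hat t]$. By \eqref{sand}, \eqref{psib} and \eqref{E},
\begin{equation}\label{frozen}
\hat q\le p(t)\le\hat q+C\ell^2\qquad\text{in }B_{r_j}\times J' .
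\end{equation}
Set $B'=B_{r_j-2\rho_j}$ and $Z=B'\cap\{\hat q\le m_j\}$. We claim that
\begin{equation}\label{var}
\Var_{J'}p(z,\cdot)\le C\omega_j\ell^2\qquad\text{for all }z\in Z .
\end{equation}
We may assume that $p(z,t)>0$ for some $t\in J'$. By Lemma~\ref{ell}(i) and \eqref{frozen}, there is then a point $y$ within distance $C\ell$ of $z$ with $0<\hat q(y)\le m_j$. Hence \eqref{qflat} applies to $\hat q$ at $y$. By \eqref{frozen} and Lemma~\ref{ell}(i) again, for $t\in J'$ and $C\ell\le\rho\le\rho_{j+1}$, the function $p(t)$ vanishes on a ball of radius $\rho/8$ inside $B_\rho(y)$. So does $\psi(t)$, for a.e.\ $t$.

Lemma~\ref{ell}(iv) and \eqref{psib} now give $\psi(t)\le C\omega_j(1+E(t))$ in a fixed neighborhood of $z$. By \eqref{E}, the negative variation of $p(z,\cdot)$ on $J'$ is at most $C\omega_j\ell^2$. By \eqref{sand}, its net increase is at most $m_j\le\omega_j\ell^2$. This proves \eqref{var}.

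\medskip
\textit{Step 5: proof of (B$_{j+1}$) for most times.} If $\delta\ge\ell^2$, then (A$_j$) gives $U_t\le\ell^2\delta$, which is enough. So let $t_*\in I_j\cap J$ with $t_*\le\hat t$, and let $\delta<\ell^2$. Then $t,t_*\in J'$.

Let $\zeta\in C_c^\infty(B')$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $B_{r_j-3\rho_j}$, and let $D'=B'\setminus Z$. By \eqref{frozen}, $\overline{D'}\subset\Oc(t)\cap\Oc(t_*)$, so $U_t$ is continuous near $\overline{D'}$. Let $U^\sharp$ be equal to $\zeta U_t$ on $Z$ and harmonic in $D'$, with $U^\sharp-\zeta U_t\in H^1_0(D')$. Representing $U^\sharp$ by harmonic measure, we have
\[
\int_{B'}U^\sharp=\int_ZU_t\,d\varpi ,
\]
where $\varpi$ is a measure of mass at most $|B_1|$ which does not depend on $t$ or $t_*$.

By \eqref{gain}, $v=|U_t-U^\sharp|_+$ satisfies $\Delta v\ge\frac\delta4\one_{\{v>0\}}$ in $D'$. In $B_{r_j-3\rho_j}$ it agrees with a nonnegative function of $H^1_0(D')$, so the inequality holds in this whole ball. Since $v\le U_t$, \eqref{dead} and (B$_j$) give $U_t\le U^\sharp$ in $B_{r_{j+1}}$. On $Z$ we have $U_t\le|P-p(t)|+C\ell^2\delta$. Therefore
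\[
\int_{B_{r_{j+1}}}U_t\le\Pi(t_*)-\Pi(t)+C\ell^2\delta,\qquad\Pi(t):=\int_Z\Var_{[\hat t-2\ell^2,t]}p(z,\cdot)\,d\varpi(z).
\]
The function $\Pi$ is nondecreasing, and $\Pi(\hat t)\le C\omega_j\ell^2$ by \eqref{var}. By the weak maximal inequality, $\Pi(t_*)-\Pi(t)\le\frac12b_{j+1}\delta$ for all $t<t_*$ in $J'$, unless $t_*$ lies in a set of measure $C\omega_j\ell^2/b_{j+1}$. Outside this set, (B$_{j+1}$) holds.

\medskip
\textit{Step 6: conclusion.} Summing over the intervals $J$, we see that $I_j\setminus I_{j+1}$ has outer measure at most $C\tau\omega_j/b_{j+1}$. The sum over $j$ is at most $C\tau\ell_0^\alpha$, which is less than $\tau/(16C_1)$ for small $\ell_0$. For each remaining $t_*\in I_0$, \eqref{sand} holds for all $j$. So, in $B_{1/2}$, the function $p(t_*)$ is a uniform limit of continuous functions with $|\Delta q|\le2$. This completes the proofs of Proposition~\ref{times} and Theorem~\ref{T3}. \qed

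\begin{appendices}
\section{Subharmonic functions and the obstacle problem}\label{app}

\begin{lemma}\label{ell}
Let $v\in H^1(B_{2r})$ be nonnegative, and let $\vartheta\in(0,1)$.
\begin{enumerate}
\item[(i)] If $\Delta v\ge f\one_{\{v>0\}}$ for a constant $f>0$, and $\fint_{B_{2r}}v\le c_dfr^2$, then $v=0$ in $B_{r/2}$.
\item[(ii)] If $\Delta v\le\varsigma$ for a measure $\varsigma\ge0$, and $v$ vanishes on a fraction $\vartheta$ of $B_r$, then $\fint_{B_r}v\le Cr^{2-d}\varsigma(B_{2r})$.
\item[(iii)] If $v$ is subharmonic and $0$ is a density point of $\{v=0\}$, then $\sup_{B_\rho}v=O(\rho^N)$ for all $N$.
\item[(iv)] If $r\le1$, $\Delta v\ge-k$, and $v$ vanishes on a fraction $\vartheta$ of $B_\rho$ for all $\rho\in[\ell,r]$, then
\[
\sup_{B_\ell}v\le C(\ell/r)^\alpha\Big(\sup_{B_r}v+\|k\|_{L^{2d}(B_r)}\Big).
\]
\end{enumerate}
The constants $C$ and $\alpha\in(0,1)$ depend only on $d$ and $\vartheta$.
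\end{lemma}

\begin{proof}
These facts are classical, and we recall the arguments.

(i) The mean value inequality gives $v\le fr^2/(16d)$ in $B_r$. For $y\in B_{r/2}$, the function $|v-\frac f{2d}|x-y|^2|_+$ is subharmonic with compact support in $B_r$, so it vanishes. Since $y$ is arbitrary, $v=0$ in $B_{r/2}$.

(ii) The Green potential $u$ of $\varsigma$ in $B_{2r}$ satisfies $\int u\le Cr^2\varsigma(B_{2r})$, and $v+u$ is superharmonic. By the weak Harnack inequality,
\[
\fint_{B_r}v\le C\inf_{B_r}(v+u)\le C\fint_{B_r\cap\{v=0\}}u .
\]

(iii) We have $\sup_{B_\rho}v\le C\fint_{B_{2\rho}}v\le o(1)\sup_{B_{2\rho}}v$, and we iterate.

(iv) The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied to $\sup_{B_{4\rho}}v-v$, gives
\[
\sup_{B_\rho}v\le(1-1/C)\sup_{B_{4\rho}}v+C\rho^{3/2}\|k\|_{L^{2d}}\qquad\text{for }\ell\le\rho\le r/4,
\]
and we iterate.
\end{proof}

We use two facts on nonnegative solutions of $\Delta q=F\one_{\{q>0\}}$, due to Caffarelli \cite{Ca77,Ca98} and to Kinderlehrer and Nirenberg \cite{KN}. See also \cite{Bl,PSU}.

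\begin{enumerate}
\item[(O1)] There is $\eps_*=\eps_*(d)>0$ with the following property. If $F=1$ and $q$ is $2\eps_*$-flat in $B_1$, then in $B_{1/2}$ the free boundary is a $C^{2,\alpha}$ graph and $q$ is $C^{2,\alpha}$ up to it, with universal bounds.
\item[(O2)] Let $F$ be positive and H\"older continuous, and let $\{q=0\}$ have positive upper density at a free boundary point. Then the free boundary is $C^{1,\alpha}$ near this point, for some $\alpha>0$. If $F\in C^{1,\alpha}$, it is $C^{2,\alpha}$.
\end{enumerate}

By Lemma~\ref{ell}(i), we can take $\eps_*$ so small that a solution with $F\ge\frac12$ which is $\eps_*$-flat in a ball of radius $\rho$ vanishes on a ball of radius $\rho/4$ inside it. The next lemma is a form of Blank's stability theorem \cite{Bl}.

\begin{lemma}\label{flat}
For each $\eps\in(0,\eps_*]$ there are $\kappa,\eta\in(0,\frac1{10})$ with the following property. Let $|F-1|\le\eta$, and let $q$ be $\eps_*$-flat in $B_\rho(y)$. If $y'\in B_{\rho/4}(y)\cap\overline{\{q>0\}}$, $\rho'\le\kappa\rho$ and $q(y')\le\eta\rho'^2$, then $q$ is $\eps$-flat in $B_{\rho'}(y')$.
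\end{lemma}

\begin{proof}
Take $B_\rho(y)=B_1$. Let $\tilde q$ be the solution with $F=1$ and the same boundary values, so that $|q-\tilde q|\le C\eta$. By (O1) there is $\kappa$ such that $\tilde q$ is $\frac\eps2$-flat in every ball of radius at most $\kappa$ centered at a free boundary point in $B_{1/3}$.

The point $y'$ is within $C\sqrt\eta$ of such a point. If $\tilde q(y')>0$, this holds because $\tilde q$ grows quadratically away from its free boundary. If $\tilde q(y')=0$, it follows from Lemma~\ref{ell}(i) applied to $q$. For $\eta\ll\eps^2\kappa^4$, this proves the lemma when $\kappa^2\le\rho'\le\kappa$. For smaller $\rho'$, it shows that $q$ is $\eps_*$-flat in $B_\kappa(y')$, and we repeat the argument in this ball.
\end{proof}
\end{appendices}

\end{document}
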